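\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[top=1in,bottom=1.25in,left=1.1in,right=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfr}{\mathbf{r}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\tor}{\mathcal{T}^3}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Dt}{\mathrm{D}_t}
\newcommand{\Db}{\overline{\mathrm{D}}_t}
\newcommand{\dd}{\,\mathrm{d}}
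\newcommand{\rb}{\bar\varrho}
\newcommand{\ub}{\bar{\mathbf{u}}}

\begin{document}

\title[Self-similar blow-up for the compressible FENE model]{Self-similar blow-up for the compressible Navier--Stokes equations and the FENE dumbbell model with a stiff pressure law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that strong solutions of the three-dimensional compressible FENE dumbbell model without centre-of-mass diffusion can blow up in finite time, for every sufficiently large adiabatic exponent $\gamma$. The data are smooth, periodic and free of vacuum, and there is no external force. The singularity is described by a smooth backward self-similar solution of the isentropic Navier--Stokes equations, in which inertia, pressure and viscosity have the same order. We construct this solution by a shooting argument. In the absence of polymers, we obtain blow-up for the compressible Navier--Stokes equations for all large $\gamma$, whereas the known implosions require $\gamma<1+2/\sqrt3$.
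\end{abstract}

\maketitle

\section{Introduction}

A dilute polymer solution is usually modelled on two scales: the solvent is a viscous continuum, and the molecules are described statistically. In Warner's FENE model \cite{W}, a molecule is a spring whose end-to-end vector $\bq$ lies in the ball $B=B(0,\sqrt b)\subset\R^3$, where $b>2$. The spring potential, the spring force and the Maxwellian are
\[
U=-\frac b2\log\Big(1-\frac{|\bq|^2}{b}\Big),\qquad \bF=\nabla_\bq U=\frac{\bq}{1-|\bq|^2/b},\qquad M=\frac{e^{-U}}{\int_Be^{-U}\dd\bq}.
\]
For a compressible solvent on the torus $\tor$, the density $\varrho(t,\bx)$, the velocity $\bu(t,\bx)$ and the polymer distribution $\psi(t,\bx,\bq)$ satisfy
\begin{align}
\partial_t\varrho+\Div(\varrho\bu)&=0,\label{cont}\\
\partial_t(\varrho\bu)+\Div(\varrho\bu\otimes\bu)+\nabla p(\varrho)&=\Div\mathbb S(\nabla\bu)+\Div\TT(\psi),\label{mom}\\
\partial_t\psi+\Div(\bu\psi)+\Div_\bq\big((\nabla\bu)\bq\psi\big)&=\frac{A_{11}}{4\lambda}\Div_\bq\Big(M\nabla_\bq\frac\psi M\Big),\label{FP}
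\end{align}
with zero flux through $\partial B$. The constitutive laws are
\[
p(\varrho)=a\varrho^\gamma,\quad
\mathbb S(\nabla\bu)=\mu^S\big(\nabla\bu+\nabla^T\bu-\tfrac23\Div\bu\,\mathbb I\big)+\mu^B\Div\bu\,\mathbb I,\quad
\TT(\psi)=\int_B\psi\,\bF\otimes\bq\dd\bq,
\]
with constants $a,\mu^S,A_{11},\lambda>0$, $\mu^B\ge0$ and $\gamma>1$.

For an incompressible solvent, Masmoudi constructed local strong solutions \cite{M08} and global weak solutions \cite{M13}. In the compressible case, Barrett \& S\"uli \cite{BS} obtained global weak solutions for a model with centre-of-mass diffusion, and Jiang, Liu \& Zhang \cite{JLZ} obtained classical solutions near equilibrium for a related micro-macro model. Breit \& Mensah \cite{BM} proved that \eqref{cont}--\eqref{FP} is locally well-posed for large data and gave a blow-up criterion. Their work leaves open whether these solutions are global.

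This question is only partly understood even for $\psi=0$, that is, for the isentropic Navier--Stokes equations. Xin's breakdown theorem \cite{X} relies on vacuum. Singularities from smooth data with positive density were found by Merle, Rapha\"el, Rodnianski \& Szeftel \cite{MRRS}. Their result was extended to $\gamma=7/5$ by Buckmaster, Cao-Labora \& G\'omez-Serrano \cite{BCG}, to $\gamma=5/3$ by Shao, Wei, Wang \& Zhang \cite{SWWZ}, and to the torus by Cao-Labora, G\'omez-Serrano, Shi \& Staffilani \cite{CGSS}. All these solutions follow an imploding solution of the \emph{Euler} equations. Viscosity must then be of lower order, which confines the construction to $\gamma<1+2/\sqrt3$.

Leray's proposal \cite{L} for incompressible flow was to look instead for a singularity which is invariant under the scaling of the viscous equations. This was ruled out by Ne\v cas, R\r u\v zi\v cka \& \v Sver\'ak \cite{NRS} and Tsai \cite{T}. The isentropic equations also have a scaling, which was studied by Lei \& Xin \cite{LX} in their work excluding type I singularities with a small constant. The results on backward self-similar compressible flows that we know of are likewise negative, see \cite{GJ,GIL}.

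We show that Leray's proposal succeeds for compressible flow in three dimensions when $\gamma$ is large (Theorem \ref{thm:profile}). We then prove that this singularity occurs for \eqref{cont}--\eqref{FP} on the torus (Theorem \ref{thm:main}). To our knowledge, these are the first singularities of the isentropic Navier--Stokes equations from smooth non-vacuum periodic data in a range of exponents above $1+2/\sqrt3$. They also appear to be the first such singularities of the compressible FENE model with $\psi\neq0$.

The strategy is as follows. In Section \ref{sec:profile} we reduce the profile equation to an autonomous system. An algebraic factorisation shows that the density can turn around only in an explicit range of compression rates, and this leads to a shooting argument of Wa\.zewski type. Section \ref{sec:fluid} shows that the profile is stable up to finitely many directions. Section \ref{sec:FP} treats the polymers. The usual Maxwellian-weighted estimate contains the factor $\exp\int\|\nabla\bu\|_{L^\infty}^2\dd t$, which is far too large near the singularity. We use instead that the flow shortens the dumbbells, so that finitely many moments determine the stress up to a very small remainder. Section \ref{sec:coupled} removes the unstable directions by Brouwer's theorem. The combination of energy estimates, a spectral splitting and a topological argument follows the scheme of \cite{MRRS,CGSS}.

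\section{Preliminaries and main result}

\subsection{Notations}
We take $\tor=[-\pi,\pi)^3$. Derivatives without a subscript act on $\bx$. We write $f\lesssim g$ for $f\le Cg$, and $f\approx g$ for $f\lesssim g\lesssim f$. The blow-up time $T$ is a small parameter, and constants never depend on $T$ or $t$. We set
\[
\alpha=\frac1\gamma,\qquad\beta=\frac{1+\alpha}2,\qquad r=\frac1\beta,\qquad\eta=\frac1{10},
\]
so that $\alpha r=2-r$. Except in Remark \ref{rem:none}, we assume $\alpha\le1/50$. The self-similar variables and the local length scale are
\[
L=(T-t)^\beta,\qquad\by=\bx/L,\qquad\tau=-\log(T-t),\qquad\ell=(|\bx|_*^2+L^2)^{1/2}.
\]
Here $|\bx|_*^2$ is smooth and periodic, equals $|\bx|^2$ for $|\bx|\le3$, and is positive elsewhere. We write $L_0,\tau_0$ for the values at $t=0$, and $\langle\by\rangle=(1+|\by|^2)^{1/2}$.

\subsection{Function spaces}
The space $L^2_M(B)$ has the norm $(\int_B|\psi|^2M^{-1}\dd\bq)^{1/2}$. Since $b>2$, we have $\int_B|\bF|^2M\dd\bq<\infty$ and hence $|\TT(\psi)|\lesssim\|\psi\|_{L^2_M}$. For functions of $\bx$ we use
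\[
\|f\|_{m,\sigma}^2=\sum_{j\le m}\int\ell^{2j-2\sigma-3}|\nabla^jf|^2\dd\bx.
\]
Cover $\tor$ by balls of radius comparable to $\ell$, with bounded overlap, and rescale. The usual Sobolev inequalities give
\begin{equation}\label{sob}
|\nabla^jf|\lesssim\ell^{\sigma-j}\|f\|_{j+2,\sigma},\qquad
\|fg\|_{m,\sigma+\sigma'}\lesssim\|f\|_{m,\sigma}\|g\|_{m,\sigma'}\quad(m\ge2).
\end{equation}
Moreover, $\|f\|_{m,\sigma}\lesssim\|f\|_{m,\sigma'}\le L^{\sigma-\sigma'}\|f\|_{m,\sigma}$ for $\sigma\le\sigma'$. For functions of $\by\in\R^3$ we use the same norms with $\ell=\langle\by\rangle$. The Hilbert space $X$ consists of the pairs $(\theta,\mathbf V)$ on $\R^3$ with
\[
\|(\theta,\mathbf V)\|_X^2=\|\theta\|_{2,2\eta}^2+\|\mathbf V\|^2_{2,2\eta+1-r}<\infty.
\]

\subsection{Main result}
We recall the local theory from \cite[Theorems 2.3 and 4.2, Corollary 5.4]{BM}.

\begin{theorem}[Breit \& Mensah]\label{thm:BM}
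Let $m\ge4$, $(\varrho_0,\bu_0)\in W^{m,2}(\tor)$, $\varrho_0>0$ and $\psi_0\in W^{m,2}(\tor;L^2_M)$. Then \eqref{cont}--\eqref{FP} has a unique strong solution on a maximal interval $[0,T_{\max})$. It is continuous in time with values in these spaces, $\varrho>0$, and $\bu\in L^2_{\rm loc}([0,T_{\max});W^{m+1,2})$. On bounded time intervals, the norm of $\psi$ is bounded in terms of its initial value and $\int\|\bu\|^2_{W^{m+1,2}}\dd t$. If $T_{\max}<\infty$, then $\|\bu\|_{W^{2,\infty}}+\|\Div\TT(\psi)\|_{L^\infty}$ is unbounded as $t\to T_{\max}$.
\end{theorem}

In particular, if the data are smooth in $\bx$, the solution continues and stays smooth in $\bx$ as long as $\bu$ is bounded in $L^\infty_tW^{4,2}\cap L^2_tW^{5,2}$. Our main result is the following.

\begin{theorem}\label{thm:main}
There is $\gamma_0$ such that the following holds for every $\gamma\ge\gamma_0$ and all values of the other parameters, with some $n\in\mathbb N$ depending only on these. Let $K_0>0$ and let $T>0$ be sufficiently small. Assume that $0\le\varphi_0\in L^2_M(B)$ satisfies
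\begin{equation}\label{data}
\int_B\Big(1+\frac{|\bq|^2}T\Big)^n(1+U)\,\varphi_0\dd\bq\le K_0.
\end{equation}
Then there are $\varrho_0,\bu_0\in C^\infty(\tor)$ with $\varrho_0>0$ such that the solution of \eqref{cont}--\eqref{FP} with data $(\varrho_0,\bu_0,\varrho_0\varphi_0)$ has $T_{\max}=T$ for every $m\ge4$. It satisfies
\begin{equation}\label{rates}
\varrho\approx\ell^{-\frac2{\gamma+1}},\qquad
\|\bu(t)\|_{L^\infty}\approx(T-t)^{-\frac{\gamma-1}{2\gamma}},\qquad
\int_B|\bq|^2\psi\dd\bq\lesssim\ell^{\frac2{3(\gamma+1)}}\varrho.
\end{equation}
With $(\varrho_*,\bu_*)$ from Theorem \ref{thm:profile} below, we have
\begin{equation}\label{asym}
|\log(\varrho/\varrho_*)|+\ell^{r-1}|\bu-\bu_*|\lesssim\ell^{\eta}\qquad\text{for }|\bx|\le2.
\end{equation}
\end{theorem}

Thus the density stays away from zero and blows up at a single point, at the rate $(T-t)^{-1/\gamma}$. If $\varphi_0\neq0$, the same holds for the polymer number density $\int_B\psi\dd\bq=\varrho\int_B\varphi_0\dd\bq$.

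\begin{remark}
Condition \eqref{data} allows any polymer concentration $\int_B\varphi_0\dd\bq$: take a multiple of $Me^{-|\bq|^2/T}$. It also allows the equilibrium $\varphi_0=cM$ with $c\le T^n$. The choice $\varphi_0=0$ gives blow-up for the Navier--Stokes equations. We do not compute $\gamma_0$, and we do not treat centre-of-mass diffusion.
\end{remark}

The singularity is produced by the following exact solution.

\begin{theorem}\label{thm:profile}
Let $\gamma\ge\gamma_0$. There are radial functions $R,w\in C^\infty(\R^3)$ such that, with $\bW=-w\by$,
\[
\varrho_*=(T-t)^{-\alpha}R(\by),\qquad\bu_*=(T-t)^{\beta-1}\bW(\by)
\]
solve \eqref{cont}--\eqref{mom} with $\psi=0$ on $(-\infty,T)\times\R^3$. Moreover, $w(0)=\alpha/3$, $\sup w<\beta$ and, for all $j\ge0$,
\begin{equation}\label{symbol}
R\approx\langle\by\rangle^{r-2},\qquad|\nabla_\by^{j+1}\log R|\lesssim_j\langle\by\rangle^{-j-1},\qquad|\nabla_\by^j\bW|\lesssim_j\langle\by\rangle^{1-r-j}.
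\end{equation}
\end{theorem}

\section{Solving the profile equation}\label{sec:profile}

This section contains the proof of Theorem \ref{thm:profile}. We look for a density $R$ which increases away from the origin, reaches a maximum, and then decreases for ever.

\subsection{The autonomous system}
Put $y=|\by|$, $v=\beta-w$ and $\nu=\frac43\mu^S+\mu^B$. Since $\bW$ is a gradient, $\Div_\by\mathbb S(\nabla_\by\bW)=\nu\nabla_\by\Div_\by\bW$, where $\Div_\by\bW=-3w-yw'$. The profile equations are therefore
\begin{equation}\label{profile}
\alpha R+vyR'+R\Div_\by\bW=0,\qquad
\big(p(R)-\nu\Div_\by\bW\big)'=Ry\big((1-\beta)w+v(yw)'\big).
\end{equation}
We introduce a variable $s$ by $\mathrm d/\mathrm ds=vy\,\mathrm d/\mathrm dy$, denote this derivative by a dot, and set
\[
\omega=\gamma w,\qquad\delta=-\gamma\Div_\by\bW-1,\qquad P=\gamma p(R)/\nu,\qquad J=Rvy^2/\nu.
\]
Using $2\beta=1+\alpha$, we find that \eqref{profile} becomes
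\begin{equation}\label{ode}
\begin{aligned}
\dot\omega&=v(\delta+1-3\omega),&\qquad\dot P&=\delta P,\\
\dot\delta&=(Jv-P)\delta+J(2w-\beta)(\omega-1),&\qquad\dot J&=(1+w)J,
\end{aligned}
\end{equation}
where $w=\alpha\omega$ and $v=\beta-\alpha\omega$. This system is also meaningful for $\alpha=0$.

For $P_0\ge0$, the point $(\omega,\delta,P,J)=(\frac13,0,P_0,0)$ is an equilibrium. Its eigenvalues are $-3(\beta-\alpha/3)$, $-P_0$, $0$ and $1+\alpha/3$. Hence its strong unstable manifold is an analytic curve, which is parametrised by $J$ and depends continuously on $(\alpha,P_0)$. We always consider the branch $J>0$, normalised by $J(0)=1$. On this branch,
\[
\lim_{s\to-\infty}\frac\delta J=\frac{\frac23(\beta-\frac23\alpha)}{1+\frac13\alpha+P_0}>0.
\]

We shall use the quantities
\[
D=\delta+1,\qquad\xi=D-3\omega,\qquad Q=P+D,\qquad k=\omega-Q/J.
\]
Up to a negative factor, $Q$ is the effective viscous flux. Direct computation gives
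\begin{align}
\dot Q&=J\big(vD+\omega(2w-\beta-\alpha)\big),\label{Q}\\
\frac{\mathrm d}{\mathrm ds}(Jk)&=2\alpha J\omega^2,\qquad\lim_{s\to-\infty}Jk=-(P_0+1).\label{k}
\end{align}
In particular, $\alpha\dot k=2w^2-(1+w)\alpha k$, and
\begin{equation}\label{Qbound}
Q\le J\omega+P_0+1,\qquad\text{with equality if }\alpha=0.
\end{equation}

\begin{lemma}\label{lem:basic}
As long as $k\le0$, we have $D>0$. As long as $Q>0$, the solution continues and satisfies $\omega>0$, $v>0$ and $\alpha k<7/20$.
\end{lemma}

\begin{proof}
The equation $\dot v=-\alpha\xi v$ gives $v>0$. While $D\ge0$ we have $\dot\omega\ge-3v\omega$, so $\omega>0$. Suppose that $D$ first vanishes at a time when $k\le0$. Then $P=Q\ge J\omega$, and \eqref{Q} gives
\[
\dot D=J\omega(2w-\beta-\alpha)+P\ge J\omega(1-\beta-\alpha)>0,
\]
which is impossible. Once $k$ is positive it stays positive, and then $\omega=k+Q/J>0$. The bound on $\alpha k$ follows from $2w^2/(1+w)\le2\beta^2/(1+\beta)<7/20$. Finally, \eqref{Qbound}, $\dot\omega\le Q$ and $\dot P\le QP$ bound all variables on bounded intervals.
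\end{proof}

For $P_0=0$ we have $P\equiv0$ and
\[
\dot\xi=(J-3)v\xi+J\omega(1-w).
\]
Hence $\xi>0$, $\omega>1/3$ and $\delta>0$ for all $s$, and $\xi\to\infty$ as $s\to\infty$. Consequently,
\begin{equation}\label{pressureless}
P_0=0\quad\Longrightarrow\quad\omega\to\infty\ \text{ if }\alpha=0,\qquad w\to\beta\ \text{ if }\alpha>0.
\end{equation}

\subsection{The maximum of the density}
By \eqref{ode}, the sign of $\delta$ is that of $R'$. We first show that the density turns around whenever $P_0$ is small and positive.

\begin{lemma}\label{lem:max}
There are $\alpha_1,P_1,c\in(0,1)$ and $s_1>0$ such that, for $0\le\alpha\le\alpha_1$ and $0<P_0\le P_1$, the function $\delta$ has a first zero $s_*>s_1$. At this point $\omega>1$, $w<\beta/2$ and $\dot\delta<0$. Moreover,
\begin{equation}\label{almost}
\omega(s)\ge c\,\omega(s')\qquad\text{for }s_1\le s'\le s\le s_*.
\end{equation}
\end{lemma}

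\begin{proof}
Put $c=e^{-10}/20$, $C=5+8/c$ and $\Lambda=100C$. By \eqref{pressureless} and continuous dependence near $(\alpha,P_0)=(0,0)$, we can choose $s_1,\alpha_1,P_1$ such that $\delta>0$ on $(-\infty,s_1]$ and
\[
J>\Lambda,\quad\omega>\Lambda,\quad\xi>0,\quad k<0,\quad w<\tfrac25\qquad\text{at }s=s_1.
\]
Let $s_2$ be the first time after $s_1$ at which either $\delta=0$, or both $\xi\le0$ and $w\le\frac25$. On $[s_1,s_2)$ the function $\omega$ increases whenever $w\le\frac25$. Therefore
\begin{equation}\label{min}
\omega(s)\ge\min\{\omega(s'),\tfrac2{5\alpha}\}\qquad\text{for }s_1\le s'\le s<s_2,
\end{equation}
and in particular $\omega\ge\omega(s_1)>\Lambda$ there. On the same interval,
\[
\frac{\mathrm d}{\mathrm ds}\log\frac PJ=\frac{\dot\omega}{\beta-\alpha\omega}+3\omega-2-w.
\]
Integrating, we see that $P/J$ is bounded below by a positive multiple of $e^{\omega+s}$. Since $P/J\le\omega+2$ by \eqref{Qbound}, the time $s_2$ is finite. If $\delta(s_2)=0$, we set $s_*=s_2$.

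Otherwise, write $\omega_2=\omega(s_2)$. We claim that $k(s_2)\le\frac78\omega_2$. If $w(s_2)=\frac25$, this follows from Lemma \ref{lem:basic}. If $w(s_2)<\frac25$, then $\omega$ increases on $[s_1,s_2]$ by \eqref{min}. In that case $k$ stays below the nondecreasing function $2w\omega/(1+w)\le\frac47\omega$, which proves the claim. As $D(s_2)\le3\omega_2$, we obtain
\[
P/J=\omega-k-D/J\ge\omega_2/10\qquad\text{at }s=s_2.
\]
Let $s_*\le\infty$ be the first zero of $\delta$ and let $I=[s_2,\min\{s_*,s_2+5\}]$. On $I$ we have $\dot P\ge0$, $\dot J\le2J$ and $\dot\omega\ge-2\omega$. Hence $P\ge2cJ\omega_2$ and $\omega\ge2c\omega_2$. Since $c\omega_2\ge1$, this gives
\begin{equation}\label{subsonic}
Jv-P\le-cJ\omega_2,\qquad\omega-1\ge c\omega_2\qquad\text{on }I.
\end{equation}
As long as $\omega\le1.02\,\omega_2$, we have $w\le0.41$, $3v\ge\frac14$ and $\dot\delta\le J\omega_2(1-c\delta)$. Thus
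\[
\delta\le c^{-1}+3\omega_2e^{-c\omega_2(s-s_2)}\le4\omega_2,\qquad\int_{s_2}^sD\dd s'\le C.
\]
The inequality $\dot\omega\le D-\omega/4$ now yields $\omega\le\omega_2(e^{-(s-s_2)/4}+0.01)$. By continuity, these bounds hold on all of $I$. If $s_*>s_2+5$, then $w<\frac15$ on $[s_2+4,s_2+5]$. There \eqref{subsonic} gives $\dot\delta\le-c\Lambda\omega_2/10\le-80\omega_2$, which contradicts $0\le\delta\le4\omega_2$. So $s_*\le s_2+5$.

In both cases $\omega(s_*)>1$, and \eqref{almost} follows from \eqref{min} and $\dot\omega\ge-2\omega$. At $s_*$ we have $\dot\delta=J(2w-\beta)(\omega-1)\le0$, so $w\le\beta/2$. Equality would give $\dot\delta=0$ and $\ddot\delta=2J(\omega-1)\dot w<0$. This is impossible because $\delta>0$ before $s_*$.
\end{proof}

\subsection{The shooting argument}
For $(\alpha,P_0)$ as in Lemma \ref{lem:max}, let $(s_*,s^*)$ be the maximal interval on which
\[
\delta<0\qquad\text{and}\qquad Q>0.
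\]
On this interval $\dot\omega<v(1-3\omega)$, so $\omega\le\omega(s_*)$ and $w$ stays strictly below $\beta/2$. If $s^*<\infty$, we say that the solution \emph{returns} when $\delta(s^*)=0$, and that it \emph{escapes} when $Q(s^*)=0$. These cases exclude each other, since $Q=P+1$ when $\delta=0$.

\begin{lemma}\label{lem:shoot}
Returning and escaping are open conditions on $(\alpha,P_0)$. If $\alpha>0$ is small enough, then the solution returns for $P_0=P_1$ and escapes for all sufficiently small $P_0>0$.
\end{lemma}

\begin{proof}
\emph{Openness.} The zero $s_*$ is simple, so it suffices to show that both exits are transversal. At a return we have $\dot\delta\ge0$, hence $\omega\le1$. If $\omega=1$, then $\dot\delta=0$ and $\ddot\delta=J(2w-\beta)\dot\omega>0$, which contradicts $\delta<0$ before $s^*$. Thus
\begin{equation}\label{return}
\omega<1\quad\text{and}\quad\dot\delta>0\qquad\text{at a return}.
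\end{equation}
At an escape we have $D=-P<0$, $\omega\ge0$ and $2w<\beta$, so $\dot Q<0$ by \eqref{Q}.

\emph{Return.} By openness it is enough to consider $(\alpha,P_0)=(0,P_1)$. Then $k<0$, $D>0$ and $Q=J\omega+P_1+1$, so the solution cannot escape. Suppose that $s^*=\infty$. Then $Q\le P(s_*)+1$, and hence $\omega=O(e^{-s})$. The equation $2\dot\omega=D-3\omega$ shows that $D$ is integrable on $(s_*,\infty)$. Since $\dot P=(D-1)P$, we get $P\to0$. But then $D=Q-P>1$ for large $s$, a contradiction.

\emph{Escape.} Fix a small $\alpha>0$. By \eqref{pressureless}, for small $P_0$ there is $s'\in[s_1,s_*-1]$ with $w(s')\ge\frac14$. By \eqref{almost}, $w\ge c/4$ on $[s_*-1,s_*]$. Since $\alpha k(s_*-1)\ge-2\alpha$, equation \eqref{k} gives
\[
\alpha k(s_*)\ge c_1
\]
for an absolute constant $c_1\in(0,1)$, provided $\alpha$ is small. Set $s_3=4+3(4+\log(1/c_1))$ and assume also that $10\alpha\le c_1e^{-2s_3}$. On $[s_*,\min\{s^*,s_*+s_3\}]$ we have $\dot k\ge-(1+w)k\ge-2k$. Hence $\omega\ge k\ge10$ there, and
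\[
\frac{\dot\omega}\omega\le-2.9\,v,\qquad\frac{\mathrm d}{\mathrm ds}\log\frac\omega k\le1+w-2.9\,v.
\]
As $v>\frac14$, the last expression is at most $1$. For $s\ge s_*+4$ the first inequality gives $w<0.02$, so that expression is then at most $-\frac13$. Since $\omega/k\le1/c_1$ at $s_*$, the inequality $\omega>k$ cannot persist up to $s_*+s_3$. It is equivalent to $Q>0$, so $s^*\le s_*+s_3$. Finally $\omega(s^*)\ge10$, and \eqref{return} shows that the solution escapes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
Let $\alpha>0$ be as in Lemma \ref{lem:shoot}; this determines $\gamma_0$. The interval $(0,P_1]$ is connected, so some $P_0$ has $s^*=\infty$. For this solution $P$ decreases after $s_*$, so $Q$ and $D$ are bounded. Also $\limsup_{s\to\infty}\omega\le\frac13$.

We write \eqref{k} as $\frac{\mathrm d}{\mathrm ds}(Jk)=2w(Jk+Q)$. Since $0<w\le\alpha$ for large $s$, we get $Jk=O(e^{2\alpha s})$. Thus $\omega=(Jk+Q)/J$ decays exponentially. Using the same equation again, we see that $Jk$ is bounded. Together with $\dot P/P=\dot\omega/v+3\omega-1$, this gives
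\[
J\approx e^s,\qquad\omega=O(e^{-s}),\qquad P\approx e^{-s}\qquad(s\ge0).
\]

Next we bound the derivatives. We have $\dot D=hD+g$, where
\[
h=Jv-P\approx e^s,\qquad g=J\omega(2w-\beta-\alpha)+P=O(1)
\]
for large $s$. A bounded solution of such an equation equals $-\int_s^\infty e^{-\int_s^{s'}h}g(s')\dd s'$, and is therefore $O(e^{-s})$. Suppose that $D^{(i)}=O(e^{-s})$ for $i<j$. By \eqref{ode}, the derivatives of $\omega$ and $P$ up to order $j$ are $O(e^{-s})$, and those of $J$ are $O(e^s)$. Differentiating the equation for $D$ a total of $j-1$ times shows that $D^{(j)}$ is bounded. One more derivative gives $D^{(j+1)}=hD^{(j)}+O(1)$, so $D^{(j)}=O(e^{-s})$. By induction, all derivatives of $\omega$ and $D$ are $O(e^{-s})$.

Now define $R=(\nu P/(a\gamma))^\alpha$ and $y^2=\nu J/(Rv)$. Then $\dot y=vy$, and $v$ is positive with positive limits at $\pm\infty$. Hence $y$ increases from $0$ to $\infty$, and \eqref{profile} holds. Near $y=0$ all variables are analytic in $J$, and therefore in $y^2$. At infinity $y\approx e^{\beta s}$ and $y\,\mathrm d/\mathrm dy=v^{-1}\mathrm d/\mathrm ds$, so the bounds above give \eqref{symbol}.
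\end{proof}

\begin{remark}\label{rem:none}
Theorem \ref{thm:profile} does need a restriction on $\gamma$ and on the dimension. For $\gamma=3$, the last term in the equation for $\delta$ is $\frac23J(\omega-1)^2\ge0$. In two dimensions it is $\gamma J\big((w-\alpha)^2+\alpha(\beta-\alpha)\big)>0$ for every $\gamma>1$. In both cases $\delta$ stays positive, so $R$ cannot decay.
\end{remark}

\section{Estimates for the fluid system}\label{sec:fluid}

From now on the profile is fixed, and constants may depend on it. Let $\chi\in C_c^\infty(\{|\bx|<3\})$ equal $1$ for $|\bx|\le2$. On $\tor$ we set
\[
\log\rb=\chi\log\varrho_*,\quad\ub=\chi\bu_*,\quad\bar c^2=p'(\rb),\quad\Db=\partial_t+\ub\cdot\nabla,\quad\cA=\Div\mathbb S(\nabla\,\cdot\,).
\]
By \eqref{symbol} and the equations for $(\varrho_*,\bu_*)$,
\begin{equation}\label{back}
\begin{gathered}
\rb\approx\ell^{r-2},\qquad\bar c\approx\ell^{1-r},\qquad|\nabla^{j+1}\log\rb|\lesssim\ell^{-j-1},\qquad|\nabla^j\ub|\lesssim\ell^{1-r-j},\\
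|\Db\log\rb|+|\Db\log\ell|\lesssim\ell^{-r}.
\end{gathered}
\end{equation}
The function $\zeta=(T-t)\ell^{-r}\in(0,1]$ equals $\langle\by\rangle^{-r}$ for $|\bx|\le2$, and
\begin{equation}\label{zeta}
\ell^r\Db\zeta=-r(\beta-w)\frac{|\by|^2}{\langle\by\rangle^2}\quad\text{for }|\bx|\le2,\qquad
\ell^r\Db\zeta=-1+O(T)\quad\text{elsewhere}.
\end{equation}

Consider a solution of \eqref{cont}--\eqref{FP} on $[0,t_1]$, $t_1<T$, which is smooth in $\bx$. We write $\varrho=\rb e^\theta$ and $\bu=\ub+\bv$. Then
\begin{equation}\label{lin}
\begin{aligned}
\Db\theta+\Div\bv+\bv\cdot\nabla\log\rb&=G_1,\\
\Db\bv+\bv\cdot\nabla\ub+\nabla(\bar c^2\theta)-\rb^{-1}\cA\bv+\theta\rb^{-1}\cA\ub&=G_2,
\end{aligned}
\end{equation}
where $G_1=-\bv\cdot\nabla\theta+f_1$, $G_2=\mathcal N+\varrho^{-1}\Div\TT+f_2$ and
\[
\mathcal N=-\bv\cdot\nabla\bv-\nabla\Big[\bar c^2\Big(\frac{e^{(\gamma-1)\theta}-1}{\gamma-1}-\theta\Big)\Big]
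+\rb^{-1}\big[(e^{-\theta}-1)\cA\bv+(e^{-\theta}-1+\theta)\cA\ub\big].
\]
The cut-off errors $f_1,f_2$ vanish for $|\bx|\le2$ and are bounded in every $C^m$. We define
\[
\cE_{m,\sigma}=\|\theta\|_{m,\sigma}^2+\|\bv\|_{m,\sigma+1-r}^2,\qquad
\cD_{m,\sigma}=\|\theta\|_{m,\sigma+r/2}^2+\|\bv\|^2_{m+1,\sigma+1-r/2},
\]
and abbreviate $\cE=\cE_{4,\eta}$, $\cD=\cD_{4,\eta}$ and
\[
\mathcal P=\int_0^{t_1}\|\TT(\psi)\|^2_{4,2\eta-r/2}\dd t.
\]
We work under the bootstrap assumption
\begin{equation}\label{boot}
\sup_{[0,t_1]}\cE+\int_0^{t_1}\cD\dd t\le\delta_0^2,
\end{equation}
where $\delta_0$ is a small constant independent of $T$. Finally, let $\chi_1\in C_c^\infty(\{|\bx|<2\})$ equal $1$ for $|\bx|\le1$, and put
\[
Z(\tau,\by)=\big(\chi_1\theta,\,L^{r-1}\chi_1\bv\big)(t,L\by).
\]

\begin{theorem}\label{thm:energy}
If \eqref{boot} holds, then
\[
\sup_{[0,t_1]}\cE+\int_0^{t_1}\cD\dd t\lesssim\cE(0)+T+\mathcal P+\int_{\tau_0}^{\tau(t_1)}L^{-2\eta}\|Z\|_X^2\dd\tau.
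\]
\end{theorem}

On $\R^3$, with $(\varrho_*,\bu_*)$ in place of $(\rb,\ub)$ and $G_1=G_2=0$, system \eqref{lin} is autonomous in $(\tau,\by)$ for the unknown $(\theta,L^{r-1}\bv)$.

\begin{theorem}\label{thm:semi}
This system generates a strongly continuous semigroup $S(\tau)$ on $X$. The essential spectral radius of $S(1)$ is at most $e^{-2\beta\eta}$. If \eqref{boot} holds and $\tau_0\le\tau'\le\tau\le\min\{\tau'+1,\tau(t_1)\}$, then
\begin{equation}\label{duhamel}
\|Z(\tau)-S(\tau-\tau')Z(\tau')\|_X\lesssim e^{-2\beta\eta\tau'}(1+\mathcal P^{1/2}).
\end{equation}
\end{theorem}

\subsection{A priori estimates}
For $K\ge2$ we introduce the weight $\mu=e^{K\zeta}\ell^{2r-2\sigma-5}$ and the energy
\[
\widetilde\cE=\sum_{j\le m}\int\mu\ell^{2j}\big(\bar c^2|\nabla^j\theta|^2+|\nabla^j\bv|^2\big)\dd\bx,
\]
which is equivalent to $\cE_{m,\sigma}$.

\begin{lemma}\label{lem:lin}
Let $m\in\{2,4\}$ and $\sigma\in\{\eta,2\eta\}$. There are constants $K,Y,c,C>0$ such that, for small $T$, smooth solutions of \eqref{lin} with any right-hand side satisfy
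\begin{align*}
\frac{\mathrm d\widetilde\cE}{\mathrm dt}+c\,\cD_{m,\sigma}
&\le CL^{-r-2\sigma}\|Z\|^2_{L^2(|\by|\le Y)}+C\|G_2\|^2_{m-1,\sigma+1-3r/2}\\
&\quad+2\sum_{j\le m}\int\mu\ell^{2j}\bar c^2\,\nabla^j\theta\cdot\nabla^jG_1\dd\bx.
\end{align*}
\end{lemma}

\begin{proof}
Assume first that $G_1=G_2=0$. Write
\[
\theta_j=\bar c\,\ell^j|\nabla^j\theta|,\qquad v_j=\ell^j|\nabla^j\bv|,\qquad
H^2=\sum_{j<m}\theta_j^2+\sum_{j\le m}v_j^2,\qquad\mathrm d\pi=\ell^{-r}\mu\dd\bx.
\]
Apply $\nabla^j$ to \eqref{lin}, test with $\mu\ell^{2j}(\bar c^2\nabla^j\theta,\nabla^j\bv)$, and integrate by parts in the transport, pressure and viscous terms. The two terms which pair $\nabla^m\theta$ with $\nabla^m\Div\bv$ cancel. Since $\ell|\nabla\mu|\le C(1+K\zeta)\mu$, the bounds \eqref{back} give
\begin{equation}\label{raw}
\begin{aligned}
\frac{\mathrm d\widetilde\cE}{\mathrm dt}+c\int v_{m+1}^2\dd\pi
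&\le\int\Big[K\ell^r\Db\zeta\,(\theta_m^2+H^2)+\Gamma\theta_m^2\Big]\dd\pi\\
&\quad+C\int(1+K\zeta)\,H\,(\theta_m+v_{m+1}+H)\dd\pi.
\end{aligned}
\end{equation}
Here $c$ and $C$ are independent of $K$, and
\[
\Gamma=\ell^r\Big[\Db\log\big(\ell^{2m+2r-2\sigma-5}\bar c^2\big)+\Div\ub+2m\|\nabla\ub\|\Big],
\]
where $\|\cdot\|$ is the operator norm of a matrix. The function $\Gamma$ is bounded, and for $|\bx|\le2$ it is a continuous function of $\by$ alone. At $\by=0$ we have $\ell^r=T-t$, $\ell^r\nabla\ub=-\frac\alpha3\mathbb I$ and $\Db(\ell^{r-1}\bar c)=0$. Therefore
\[
\Gamma(0)=-(2m-3)\big(\beta-\tfrac\alpha3\big)+2\beta\sigma<0.
\]
Choose $y_0\le1$ such that $\Gamma\le\Gamma(0)/2$ for $|\by|\le y_0$. By \eqref{zeta}, $\ell^r\Db\zeta$ is nonpositive everywhere and at most $-c_0<0$ for $|\by|\ge y_0$.

Now fix $K$ large. Then the coefficient of $\theta_m^2$ in the first integral on the right of \eqref{raw} is everywhere below a negative constant. On the set $\{K\zeta\le1\}$, that integral and half of the viscous term absorb the last integral, and leave a multiple of $-(\theta_m^2+H^2)$. The complement of this set is a ball $\{|\by|<Y\}$. There Young's inequality leaves only $C_K\int_{|\by|<Y}H^2\dd\pi$. Interpolation on this ball bounds this term by
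\[
\epsilon\int(\theta_m^2+v_{m+1}^2)\dd\pi+C_\epsilon\int_{|\by|<Y}(\theta_0^2+v_0^2)\dd\pi
\]
for any $\epsilon>0$. The last integral is comparable to $L^{-r-2\sigma}\|Z\|^2_{L^2(|\by|\le Y)}$.

For general right-hand sides we keep the term with $G_1$. In the term with $G_2$ we integrate by parts once at order $m$ and use Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:energy}]
Apply Lemma \ref{lem:lin} with $(m,\sigma)=(4,\eta)$. By \eqref{sob}, the contribution of $\bv\cdot\nabla\theta$ is $O(\cE^{1/2}\cD)$, after an integration by parts in the term with five derivatives of $\theta$. Likewise,
\[
\|\mathcal N\|_{3,\eta+1-3r/2}^2\lesssim\cE\cD,\qquad
\|\varrho^{-1}\Div\TT\|_{3,\eta+1-3r/2}\lesssim\|\TT\|_{4,\eta-r/2}.
\]
The errors $f_1,f_2$ contribute at most $\frac c2\cD+C$. For small $\delta_0$ we absorb the nonlinear terms and integrate in time, using $\mathrm dt=L^r\mathrm d\tau$.
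\end{proof}

\subsection{The linearised flow}
\begin{proof}[Proof of Theorem \ref{thm:semi}]
Let $Z_0\in C_c^\infty(\R^3)$. For small $T$, solve the linear transport--parabolic system \eqref{lin} on $\tor$ with $G_1=G_2=0$ and with the data corresponding to $Z(\tau_0)=Z_0$. In the variables $(\tau-\tau_0,\by)$ it agrees with the whole-space system for $|\by|\le2/L_0$. Lemma \ref{lem:lin} with $\sigma=2\eta$ gives bounds for $m=2$ and $m=4$ which are uniform in $T$. Letting $T\to0$, we obtain a solution $S(\tau)Z_0$ on $\R^3$. It is continuous in $X$ and satisfies
\begin{equation}\label{quasi}
\|S(\tau)Z_0\|_X^2\le Ce^{-4\beta\eta\tau}\|Z_0\|_X^2+C\int_0^\tau\|S(\tau')Z_0\|^2_{L^2(|\by|\le Y)}\dd\tau'.
\end{equation}
Solutions which are bounded in $X$ are unique, by the part $j=0$ of the energy computation and Gronwall's lemma. By \eqref{quasi} and density, $S$ extends to a strongly continuous semigroup on $X$.

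If $Z_0$ runs through a weakly null sequence in $X$, the integral in \eqref{quasi} tends to zero by Rellich's theorem and dominated convergence. So the essential norm of $S(\tau)$ is at most $C^{1/2}e^{-2\beta\eta\tau}$ for every $\tau$. This bounds the essential spectral radius of $S(1)$.

For the nonlinear solution, $\chi_1(\theta,\bv)$ solves the whole-space system with right-hand side $\chi_1(G_1,G_2)$ plus commutators. The commutators are supported in $1\le|\bx|\le2$ and are bounded in $W^{2,2}$. By \eqref{sob},
\[
\|\bv\cdot\nabla\theta\|_{2,2\eta-r}+\|\mathcal N\|_{2,2\eta+1-2r}\lesssim\cE,\qquad
\|\varrho^{-1}\Div\TT\|_{2,2\eta+1-3r/2}\lesssim\|\TT\|_{3,2\eta-r/2}.
\]
After rescaling, the source in the equation for $Z$ therefore has $X$-norm at most $CL^{2\eta}(1+L^{r/2}\|\TT\|_{4,2\eta-r/2})$. Duhamel's formula and the Cauchy--Schwarz inequality give \eqref{duhamel}.
\end{proof}

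\section{Estimates for the Fokker--Planck equation}\label{sec:FP}

The aim of this section is to show that the elastic stress is a small perturbation. Constants may now depend on $K_0$.

\begin{theorem}\label{thm:FP}
There is $n\in\mathbb N$ with the following property. Assume \eqref{boot}, let $\psi(0)=\varrho(0)\varphi_0$ with $\varphi_0$ as in \eqref{data}, and suppose that $\ell^j|\nabla^j\theta|\lesssim1$ at $t=0$ for $j\le4$. Then
\[
\mathcal P\lesssim T^{1/2},\qquad\int_B|\bq|^2\psi\dd\bq\lesssim\ell^{2\varkappa}\varrho,\qquad\text{where }\varkappa=\frac\alpha{6\beta}=\frac1{3(\gamma+1)}.
\]
\end{theorem}

Put $\Dt=\partial_t+\bu\cdot\nabla$ and $\mathfrak d=A_{11}/(4\lambda)$. The function $\varphi=\psi/\varrho\ge0$ solves
\begin{equation}\label{phi}
\mathcal L\varphi:=\Dt\varphi+\Div_\bq\big((\nabla\bu)\bq\varphi\big)-\mathfrak d\Div_\bq(\nabla_\bq\varphi+\bF\varphi)=0,
\end{equation}
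and its initial value is independent of $\bx$. We argue along a fixed fluid trajectory. Time integrals are taken along this trajectory, and $\ell,\ell'$ denote the values at times $t\ge t'$.

\subsection{Fluid trajectories}
Let $\Lambda_\bu$ be the largest eigenvalue of the symmetric part of $\nabla\bu$. By \eqref{boot} we have $|\nabla\bu|+|\Dt\log\ell|\lesssim\ell^{-r}$.

\begin{lemma}\label{lem:traj}
We have $\ell\lesssim\ell'$ and
\[
e^{\int_{t'}^t\Lambda_\bu}\lesssim\Big(\frac\ell{\ell'}\Big)^{\varkappa},\qquad
\int_{t'}^t(\Lambda_\bu)_+\lesssim1,\qquad
e^{\int_{t'}^t\|\nabla\bu\|}\lesssim\Big(\frac{\ell'}\ell\Big)^{1/2},\qquad
e^{\int_{t'}^t\ell^{-r}}\lesssim\Big(\frac{\ell'}\ell\Big)^r.
\]
For each $\vartheta>0$, the integrals $\int_0^t(\ell/\ell')^\vartheta\ell'^{-r}\dd t'$ and $\int_0^t\ell'^{\vartheta-r}\dd t'$ are bounded.
\end{lemma}

\begin{proof}
In a core $\{|\by|\le y_1\}$ we have $(T-t)\nabla\bu=-\frac\alpha3\mathbb I+O(y_1+\delta_0)$. For small $y_1$ and $\delta_0$, it follows that in the core
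\[
(T-t)\Lambda_\bu\le-\alpha/6,\qquad(T-t)\|\nabla\bu\|\le\beta/2,\qquad\ell\approx(T-t)^\beta.
\]
Outside the core, \eqref{zeta} gives $\Dt\zeta\le-c\ell^{-r}$ if $\delta_0$ is small in terms of $y_1$. Hence a trajectory never enters the core from outside, and the part of $\int\ell^{-r}\dd t$ spent outside is bounded. That part changes each of the stated quantities only by a bounded factor or a bounded amount. Inside the core the claims follow by integration.
\end{proof}

For $1\le j\le4$ let $g_j=\ell^{r+j}|\nabla^{j+1}\bu|$. To the trajectory we attach the numbers
\[
I_0=I_1=I_2=1,\qquad I_3=I_4=I:=1+\sum_{j=3,4}\int_0^{t_1}\ell^{r+2j}|\nabla^{j+1}\bv|^2\dd t.
\]
Note that $I_iI_j\le I_{i+j}$ for $i+j\le4$. For $j\le2$, \eqref{sob} gives $\ell^{r+2j}|\nabla^{j+1}\bv|^2\lesssim\cD$. Together with \eqref{back}, \eqref{boot} and Lemma \ref{lem:traj}, this yields
\begin{equation}\label{gj}
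\int_0^t\Big(\frac\ell{\ell'}\Big)^{1/2}\ell'^{-r}(1+g_j^2)\dd t'\lesssim I_j\qquad(1\le j\le4).
\end{equation}
Regard $I$ as a function of the starting point. The flow preserves the measure $\varrho\dd\bx$, and $\varrho\lesssim\ell^{-3}$. Therefore
\begin{equation}\label{I}
\int_{\tor}I\,\varrho(0)\dd\bx\lesssim1+\int_0^{t_1}\cD\dd t\lesssim1.
\end{equation}

\subsection{A rough bound for the derivatives}
We measure the derivatives of $\varphi$ against $\varphi$ itself instead of $M$. This is an instance of the general relative entropy method of \cite{MMP}. Set
\[
N_j^2=\int_B\frac{|\nabla^j\varphi|^2}\varphi\dd\bq.
\]

\begin{lemma}\label{lem:rough}
There is $N$, independent of $n$ and $K_0$, such that $N_j^2\lesssim\ell^{-N}I_j$ for $j\le4$.
\end{lemma}

\begin{proof}
If $\mathcal Lh=h_0+\Div_\bq\mathbf h_1$ with zero total flux through $\partial B$, then
\[
\Dt\int_B\frac{h^2}\varphi
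=-2\mathfrak d\int_B\varphi\Big|\nabla_\bq\frac h\varphi\Big|^2+2\int_B\frac{h_0h}\varphi-2\int_B\mathbf h_1\cdot\nabla_\bq\frac h\varphi
\le2\int_B\frac{h_0h}\varphi+\frac1{2\mathfrak d}\int_B\frac{|\mathbf h_1|^2}\varphi.
\]
Applied to $h=\nabla^j\varphi$, this gives
\[
\Dt N_j^2\lesssim\ell^{-r}N_j^2+\sum_{i<j}|\nabla^{j-i+1}\bu|^2N_i^2.
\]
We have $N_0^2\le K_0$, and $N_j(0)=0$ for $j\ge1$. By Lemma \ref{lem:traj}, the Gronwall factor is at most a fixed power of $1/\ell$. The claim follows from \eqref{gj} by induction on $j$.

To justify the division by $\varphi$, solve \eqref{phi} with the same velocity on a smaller ball, with zero flux and smooth positive data. In Lagrangian coordinates this is a uniformly parabolic problem in $\bq$ which depends smoothly on a parameter. Its solution is bounded away from zero, so the computation is valid. As the ball increases to $B$ and the data converge in $L^2_M$, the solutions and their $\bx$-derivatives converge weakly, by the $L^2_M$ energy estimate on $[0,t_1]$ and uniqueness. The functional $\int h^2/\varphi$ is convex and weakly lower semicontinuous, so the bounds persist.
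\end{proof}

\subsection{Moment estimates}
Fix $n$ such that $2\varkappa(n-1)\ge N+3r$. We define
\[
E_l=\int_B|\bq|^{2l}\varphi\dd\bq,\qquad\Sigma=\int_B|\bq|^{2n}(1+|\bF|^2)\varphi\dd\bq.
\]

\begin{lemma}\label{lem:moments}
For $l\le n$ we have $E_l\lesssim(T^{1/2}\ell^{2\varkappa})^l$. Moreover, $\int_0^{t_1}\ell^{-N-r}\Sigma\dd t\lesssim T^{1/2}$.
\end{lemma}

\begin{proof}
Since $\bF\cdot\bq\ge0$, we have $\Dt E_l\le2l\Lambda_\bu E_l+CE_{l-1}$. By \eqref{data}, $E_l(0)\lesssim T^l$. Hence Lemma \ref{lem:traj} gives
\[
\ell^{-2\varkappa l}E_l\lesssim\big(TL_0^{-2\varkappa}\big)^l+\int_0^t\ell'^{-2\varkappa l}E_{l-1}\dd t'.
\]
Both $TL_0^{-2\varkappa}$ and $\int_0^TL^{-2\varkappa}\dd t$ are $O(T^{1-\alpha/3})$. The first claim follows by induction.

Let $\Phi=|\bq|^{2n}(1+U)$. We have $U\lesssim|\bF|$ and
\[
\Div_\bq\bF-|\bF|^2=-\Big(1-\frac2b\Big)|\bF|^2+\frac{3b}{b-|\bq|^2}.
\]
Since $b>2$, it follows that
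\[
\big((\nabla\bu)\bq-\mathfrak d\bF\big)\cdot\nabla_\bq\Phi+\mathfrak d\Delta_\bq\Phi
\le-c|\bq|^{2n}|\bF|^2+C\ell^{-r}|\bq|^{2n-2}(1+|\bF|).
\]
We test \eqref{phi} with $\ell^{-N-r}\Phi$. This is justified by concave truncation of $U$ and Fatou's lemma. Young's inequality then gives
\[
\Dt\Big(\ell^{-N-r}\int_B\Phi\varphi\dd\bq\Big)+c\,\ell^{-N-r}\Sigma\lesssim\ell^{-N-3r}E_{n-1}\lesssim T^{1/2}.
\]
By \eqref{data}, the initial value of the bracket is $O(T^{n-\beta(N+r)})=O(T)$. Integration in time completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FP}]
The second assertion is the bound on $E_1$. For the first, let $\bfm$ collect the tensors $\int_B\bq^{\otimes2l}\varphi\dd\bq$, $1\le l\le n$. Test \eqref{phi} with $\bq^{\otimes2l}$ and expand $(1-|\bq|^2/b)^{-1}$ in a geometric series, keeping the terms of total degree at most $2n$. Treating the stress in the same way, we obtain
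\begin{equation}\label{closure}
\Dt\bfm=\mathcal M(\nabla\bu)\bfm+\mathcal C_1\bfm+\mathcal C_0+\bfr_1,\qquad\TT=\varrho\,(\mathcal C_2\bfm+\bfr_2).
\end{equation}
Here the $\mathcal C_i$ are constant, and $\mathcal M(\nabla\bu)$ is the sum of the actions of $\nabla\bu$ on the tensor indices. Its quadratic form is therefore at most $2n(\Lambda_\bu)_+$. The remainder $\bfr=(\bfr_1,\bfr_2)$ is the integral of $\varphi$ against a fixed function bounded by $C|\bq|^n(1+|\bF|)$. The Cauchy--Schwarz inequality gives $|\nabla^j\bfr|^2\lesssim\Sigma N_j^2$. By Lemmas \ref{lem:rough} and \ref{lem:moments},
\begin{equation}\label{rem}
\int_0^{t_1}\ell^{-r}|\nabla^j\bfr|^2\dd t\lesssim T^{1/2}I_j\qquad(j\le4).
\end{equation}

Let $m_j=\ell^j|\nabla^j\bfm|$. Then $m_0\lesssim T^{1/2}$, and $m_j(0)=0$ for $j\ge1$. In the equation for $\nabla^j\bfm$, the coefficient of the highest-order term is at most $j\|\nabla\bu\|+2n(\Lambda_\bu)_++C$. Hence Lemma \ref{lem:traj} gives
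\[
m_j\lesssim\int_0^t\Big(\frac\ell{\ell'}\Big)^{1/2}\Big(\ell'^{-r}\sum_{i<j}g_{j-i}\,m_i+|\nabla^j\bfr|\Big)\dd t'\qquad(1\le j\le4).
\]
By \eqref{gj}, \eqref{rem} and induction, $m_j^2\lesssim T^{1/2}I_j$. The same argument, applied to $\Dt\log\varrho=-\Div\bu$, gives $\ell^{2j}|\nabla^j\log\varrho|^2\lesssim I_j$ for $1\le j\le4$. Hence $\ell^{2j}|\nabla^j\varrho|^2\lesssim\varrho^2I_j$.

Put $\vartheta=3r-5-4\eta$, which is positive because $r>1.9$. Since $\varrho\approx\ell^{r-2}$, formula \eqref{closure} implies
\[
\|\TT\|^2_{4,2\eta-r/2}\lesssim\int_{\tor}\ell^{\vartheta-r}\sum_{i+j\le4}I_i\big(m_j^2+|\nabla^j\bfr|^2\big)\,\varrho\dd\bx.
\]
We integrate first along each trajectory, using Lemma \ref{lem:traj} and \eqref{rem}, and then over the starting points. By \eqref{I},
\[
\mathcal P\lesssim T^{1/2}\int_{\tor}I\,\varrho(0)\dd\bx\lesssim T^{1/2}.\qedhere
\]
\end{proof}

\section{The coupled system}\label{sec:coupled}

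It remains to choose the data so that the unstable modes do not grow. By Theorem \ref{thm:semi}, there is $\kappa\in(\beta\eta,2\beta\eta)$ such that $\cB=e^\kappa S(1)$ has no spectrum on the unit circle. Thus $X=X_u\oplus X_s$ with invariant subspaces and $\dim X_u<\infty$. In an equivalent norm $\|\cdot\|$, both $\cB|_{X_s}$ and $(\cB|_{X_u})^{-1}$ are strict contractions. Let $\Pi$ be the projection onto $X_u$ along $X_s$. By density, there is a subspace $X'\subset C_c^\infty(\R^3)$ which $\Pi$ maps isomorphically onto $X_u$.

For $z\in X_u$ with $\|z\|\le1$, let $z_0\in X'$ satisfy $\Pi z_0=z$. We define $(\varrho_0,\bu_0)$ by
\[
(\theta,L_0^{r-1}\bv)(0,\bx)=L_0^{3\eta/2}z_0(\bx/L_0),
\]
and take $\psi_0=\varrho_0\varphi_0$. For small $T$ the perturbation is supported in $|\bx|<1$. It satisfies the hypothesis of Theorem \ref{thm:FP}, and $\cE(0)\lesssim L_0^\eta$. As long as the solution exists, we put
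\[
z_i=L_0^{-3\eta/2}e^{\kappa i}Z(\tau_0+i),\qquad e_i=z_{i+1}-\cB z_i\qquad(i=0,1,2,\dots).
\]

\begin{lemma}\label{lem:step}
The following holds for small $T$, uniformly in $z$ and $i$. If the solution exists up to $\tau_0+i$ and $\|\Pi z_j\|\le2$ for $j\le i$, then it exists up to $\tau_0+i+1$. On this time interval,
\begin{equation}\label{final}
\sup\cE+\int\cD\dd t\lesssim L_0^\eta,\qquad\|e_j\|\lesssim L_0^{\eta/2}\quad(j\le i).
\end{equation}
\end{lemma}

\begin{proof}
Consider an interval $[0,t_1]$ with $\tau(t_1)\le\tau_0+i+1$ on which \eqref{boot} holds. Theorem \ref{thm:FP} gives $\mathcal P\lesssim T^{1/2}$. Since $\kappa<2\beta\eta$, estimate \eqref{duhamel} yields $\|e_j\|\lesssim L_0^{\eta/2}$ for all completed steps. Hence the stable components of the $z_j$ are bounded. The unstable components are bounded by assumption. A second use of \eqref{duhamel} gives
\[
\|Z(\tau)\|_X\lesssim L_0^{3\eta/2}e^{-\kappa(\tau-\tau_0)}.
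\]
Since $\kappa>\beta\eta$, we have $\int L^{-2\eta}\|Z\|_X^2\dd\tau\lesssim L_0^\eta$. Theorem \ref{thm:energy} now gives the first bound in \eqref{final}, because $T^{1/2}\le L_0^\eta$. For small $T$ this strictly improves \eqref{boot}. The claim follows by continuity and Theorem \ref{thm:BM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\chi_2:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$, and equal to $0$ on $[\frac32,\infty)$. Define
\[
\widetilde e_i(z)=\Big(\prod_{j\le i}\chi_2(\|\Pi z_j\|)\Big)\Pi e_i,
\]
with the value zero as soon as one of the factors vanishes. By Lemma \ref{lem:step}, $\widetilde e_i$ is defined on the closed unit ball of $X_u$, and $\|\widetilde e_i\|\lesssim L_0^{\eta/2}$.

Each $\widetilde e_i$ is continuous. Indeed, take two solutions which satisfy \eqref{boot} on a fixed interval $[0,t_1]$. The usual difference estimate (cf.\ \cite[Sections 3.3 and 4.2]{BM}) gives a Gronwall inequality for
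\[
\|\varrho^1-\varrho^2\|_{L^2}^2+\|\bu^1-\bu^2\|_{L^2}^2+\epsilon\|\psi^1-\psi^2\|^2_{L^2(\tor;L^2_M)}.
\]
Here $\epsilon>0$ is so small that viscosity absorbs the term containing $\epsilon\|\nabla(\bu^1-\bu^2)\|_{L^2}^2$. Interpolation with the $W^{4,2}$ bounds gives continuous dependence of $Z$ in $X$.

For small $T$, the map
\[
z\longmapsto-\sum_{i\ge0}(\cB|_{X_u})^{-i-1}\widetilde e_i(z)
\]
therefore sends the closed unit ball of $X_u$ continuously into itself. By Brouwer's theorem it has a fixed point. For this $z$, induction on $i$ gives
\[
\Pi z_i=-\sum_{j\ge i}(\cB|_{X_u})^{i-j-1}\widetilde e_j(z),\qquad\|\Pi z_i\|\le1,\qquad\widetilde e_i=\Pi e_i.
\]
Lemma \ref{lem:step} thus applies for every $i$. The solution exists on $[0,T)$, is smooth in $\bx$, and satisfies $\cE\lesssim L_0^\eta$.

By \eqref{sob} we have $|\theta|+\ell^{r-1}|\bv|\lesssim L_0^{\eta/2}\ell^\eta$, which proves \eqref{asym}. Together with \eqref{back}, $\bW\not\equiv0$ and Theorem \ref{thm:FP}, it also proves \eqref{rates}. In particular $\varrho(t,0)\to\infty$ as $t\to T$, and so $T_{\max}=T$.
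\end{proof}

\begin{remark}
Other versions of the model add an osmotic term $-c\,(\int_B\psi\dd\bq)\,\mathbb I$ to the stress. For our data this term is a constant multiple of $\varrho\,\mathbb I$, which contributes $O(T)$ to $\mathcal P$. The proof is therefore unchanged.
\end{remark}

\end{document}
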